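\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\wn}[1]{[\![#1]\!]}
\newcommand{\bx}{\boldsymbol{\xi}}
\newcommand{\by}{\boldsymbol{\eta}}

\begin{document}
\title[Operators on Haagerup $L^p$-spaces for $0<p<1$]{Weighted Composition Operators and Isomorphisms of Haagerup $L^p$-spaces for $0<p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
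\subjclass[2020]{46L52, 47B33, 46A16, 46L36}

\begin{abstract}
For $0<p<1$ we show that every completely bounded operator from the $L^p$-space of a type III factor into a Haagerup $L^p$-space is a weighted composition operator. For McDuff factors every bounded operator is one, with a Jordan $*$-morphism as its symbol. It follows that two injective type III factors have isomorphic $L^p$-spaces precisely when their flows of weights have a common finite extension.
\end{abstract}

\maketitle

\section{Introduction}

On a measure space, a weighted composition operator is a map $f\mapsto w\cdot(f\circ\sigma)$, where $\sigma$ is a non-singular point transformation. For $p\geq1$ such maps are rather special operators on $L^p$. For $0<p<1$ they account for everything. Following Kwapie\'n's work on $L^0$ \cite{Kw}, Kalton \cite{Kal} proved that each bounded operator on $L^p[0,1]$ has the form $Tf=\sum_n w_n\cdot(f\circ\sigma_n)$. For von Neumann algebras the place of point transformations is taken by normal Jordan $*$-morphisms, and the resulting composition operators on Haagerup $L^p$-spaces were introduced by Goldstein and Labuschagne \cite{GL}. They worked with exponents $p\geq 1$ and posed two problems: to decide which morphisms induce bounded operators, and to recognise the induced operators among all bounded ones. We take up the second problem for type III factors and $0<p<1$, and find that Kalton's answer persists.

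Let $\M$ be a type III factor with separable predual, $h$ the density of a faithful normal state on it, and $r=p/(1-p)$. Suppose that $\M$ is McDuff, that is, it absorbs the hyperfinite II$_1$ factor tensorially. All injective type III factors have this property. In section 4 we prove that \emph{every} bounded operator $T$ from $L^p(\M)$ into the $L^p$-space of a properly infinite algebra $\N$ is given by
\begin{equation}\label{form}
T(h^{1/(2p)}xh^{1/(2p)})=\alpha\,k^{1/(2r)}J(x)k^{1/(2r)}\,\beta\qquad(x\in\M).
\end{equation}
Here $J:\M\to\N$ is a normal Jordan $*$-morphism, $k$ is the density of a positive functional whose modular group preserves the algebra generated by $J(\M)$, and $\alpha,\beta\in L^2(\N)$. Thus $T$ is a composition operator on $L^r$ placed between two weights. For completely bounded operators we need no McDuff assumption, $J$ is a $*$-homomorphism, and we obtain an exact formula for the norm. Whether the McDuff assumption can also be dropped for bounded operators is left open.

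In section 5 we use this description to decide when two such spaces are isomorphic. For $p\geq1$, Haagerup, Rosenthal and Sukochev \cite{HRS} showed that the injective factors $R_\lambda$ of type III$_\lambda$, $0<\lambda\leq1$, all have the same $L^p$-space up to complete isomorphism. Gao, Huang and Zhu \cite{GHZ} recently classified the hyperfinite type III case for $1\le p\ne 2<\infty$, in terms of maps in both directions between flows of weights. For $p<1$ the results known to us separate algebras of different types: finite from infinite \cite{SX}, and semifinite from type III \cite{HS}. We show that $L^p(\M)$ determines a McDuff factor $\M$, among such factors, exactly up to finite index and passage to the opposite algebra. For injective type III factors this gives a complete classification by flows of weights, which differs from the one for $p\geq1$. For instance, if $0<\lambda,\mu<1$, then
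\[
L^p(R_\lambda)\simeq L^p(R_\mu)\quad\Longleftrightarrow\quad\log\lambda/\log\mu\in\mathbb Q .
\]

Several earlier ideas enter the proofs. Step (I) below is a weak second order form of the noncommutative Khintchine inequality. The iterated inequality for $p\geq1$ is in \cite{HP}, and the first order inequality for $p<1$ is due to Pisier and Ricard \cite{PR}. Our argument is an analytic counterpart of the decomposition of polynomial matrices of low rank in \cite{EGOW}. Step (III) is a change of density in the manner of Maurey; see \cite{PR,CLR} for other noncommutative instances. The data produced in Step (IV) are those which describe $2$-isometries in \cite{JRS}. The index estimate in section 5 is a variant of Longo's argument for conjugate endomorphisms \cite{Lo}.

\section{Prerequisites}

Throughout, $0<p<1$ and $1/p=1+1/r$. The letter $C$ denotes constants depending only on $p$. All von Neumann algebras have separable preduals. We fix a type III factor $\M$ with a faithful normal state $\varphi$, and a properly infinite algebra $\N$. The last assumption loses nothing, since $L^p(\N)$ is always a corner of $L^p(\N\bar\otimes B(\ell^2))$. We refer to \cite{Tak} for modular theory and to \cite{Tp,FK} for $L^p$-spaces and measurable operators.

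Let $\widetilde\N$ be the core of $\N$, with trace $\tau$ and dual action $\theta$, so that $\tau\circ\theta_s=e^{-s}\tau$. For $0<q<\infty$ the space $L^q(\N)$ consists of the $\tau$-measurable $x$ with $\theta_s(x)=e^{-s/q}x$. Such an $x$ has its supports in $\N$ and satisfies
\begin{equation}\label{dist}
\tau\big(1_{(t,\infty)}(|x|)\big)=t^{-q}\|x\|_q^q\qquad(t>0).
\end{equation}
Hence on $L^q(\N)$ convergence in norm is convergence in measure. We write $\tr$ for the canonical functional on $L^1$, and $h\in L^1(\M)$ for the density of $\varphi$. The tracial norms of the core are written $\|\cdot\|_{1,\tau}$ and $\|\cdot\|_{2,\tau}$, and $\rk x=\tau(\supp|x|)$. Matrices carry the unnormalised trace, and $X^t$ is the transpose of $X$.

We use the following facts freely. H\"older's inequality holds for all exponents. If $xx^*\leq yy^*$ with $x,y\in L^q(\N)$, then $x=yc$ for a contraction $c\in\N$. Positive powers are uniformly continuous on bounded subsets of $L^q(\N)_+$ \cite{Ra}. If $g$ is increasing and concave with $g(0)=0$, then $x\mapsto\tau(g(|x|))$ is subadditive, and lower semicontinuous in measure \cite{FK}.

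A map $S$ between $L^p$-spaces is \emph{completely bounded} if $\|[S(x_{ij})]\|_p\leq\|S\|_{\cb}\|[x_{ij}]\|_p$ for all finite matrices. It is \emph{completely co-bounded} if such an estimate holds with $[S(x_{ij})]^t$ on the left. The canonical product-reversing isometry $x\mapsto x^\circ$ of $L^p(\M)$ onto $L^p(\M^{\op})$ interchanges the two notions.

Since $\M$ has type III, there is for each $n$ a row $w$ over $\M$ with $w^*w=1_n$. An $n\times n$ matrix $x=u|x|$ over $L^p(\M)$ therefore factors as
\begin{equation}\label{fact}
x=\xi z\eta,\qquad \|\xi\|_2\|z\|_r\|\eta\|_2=\|x\|_p,
\end{equation}
with the column $\xi=u|x|^{p/2}w^*$, the row $\eta=w|x|^{p/2}$, and $z=w|x|^{1-p}w^*\in L^r(\M)$.

\begin{lemma}\label{concave}
The function $\|\cdot\|_p^p$ is concave on $L^p(\N)_+$. For each $\varepsilon>0$ there is $\delta>0$ such that $\|x-y\|_p<\varepsilon$ whenever $x,y\geq0$ satisfy $\|x\|_p^p,\|y\|_p^p>1-\delta$ and $\|(x+y)/2\|_p^p<1+\delta$.
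\end{lemma}

\begin{proof}
Put $\Lambda(x)=\tau(\log(1+|x|))$. By \eqref{dist}, on $L^p(\N)$ this is a constant multiple of $\|x\|_p^p$. Let $z=(x+y)/2$ and $c=(1+z)^{-1/2}(x-z)(1+z)^{-1/2}$. If $x,y$ are bounded positive operators of finite rank in the core, then multiplicativity of the Fuglede--Kadison determinant gives
\[
2\Lambda(z)-\Lambda(x)-\Lambda(y)=-\tau(\log(1-c^2))\geq\|c\|_{2,\tau}^2 .
\]
The spectral truncations of an element of $L^p(\N)$ converge to it with respect to $\Lambda$, and so in measure. By Fatou's lemma the inequality between the outer terms extends to $L^p(\N)_+$. This proves concavity. Under the hypothesis of the second claim, $c$ is small in measure while $z$ is bounded in measure, so $x-y$ is small.
\end{proof}

\begin{lemma}\label{weak}
Let $g\in L^q(\N)$. If $\zeta_n\to\zeta$ weakly in $L^2(\N)$ and $g\zeta_n\to y$ in norm, then $y=g\zeta$. The same holds for right multiplication.
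\end{lemma}

\begin{proof}
Put $y_n=g\zeta_n-y$, and pass to a subsequence for which $b^2=\sum4^ny_ny_n^*$ converges. Then $y_n=2^{-n}bc_n$ with contractions $c_n$. So convex combinations of tails of $(y_n)$ tend to $0$. Choose them so that the corresponding combinations of the $\zeta_n$ converge in norm.
\end{proof}

\begin{lemma}\label{modular}
Let $k\in L^1(\N)_+$ be faithful, let $\Delta^{it}\zeta=k^{it}\zeta k^{-it}$ on $L^2(\N)$, and let $s>0$. For $\zeta,\zeta'\in L^2(\N)$ we have $\zeta k^s=k^s\zeta'$ if and only if $\zeta$ is in the domain of $\Delta^{-s}$ and $\zeta'=\Delta^{-s}\zeta$.
\end{lemma}

\begin{proof}
The solutions $(\zeta,\zeta')$ form a closed subspace, invariant under $\Delta^{it}\oplus\Delta^{it}$. It contains the graph of $\Delta^{-s}$, as one checks on the core of vectors $xk^{1/2}$ with $x$ entire. Conversely, smoothing a solution with Gaussian kernels gives solutions $(\zeta_n,\zeta_n')\to(\zeta,\zeta')$ with $\zeta_n$ in the domain of $\Delta^{-s}$. Since $k^s$ is injective, $\zeta_n'=\Delta^{-s}\zeta_n$, and $\Delta^{-s}$ is closed.
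\end{proof}

\section{Defining weighted composition operators}

In Kalton's theorem, boundedness of $\sum w_n\cdot(f\circ\sigma_n)$ means that the image of the measures $|w_n|^p\,dt$ under the maps $\sigma_n$ has a bounded density. We use a domination condition of the same kind.

Call a normal $*$-homomorphism $\pi:\M\to\N$ \emph{expected} if there is a faithful normal conditional expectation $\cE$ of $\pi(1)\N\pi(1)$ onto $\pi(\M)$. We allow $\pi=0$. Let $k$ be the density of $\varphi\circ\pi^{-1}\circ\cE$, with $k=0$ if $\pi=0$. For $\pi\ne0$ the composition operators
\[
C_\pi:h^{1/(2q)}xh^{1/(2q)}\mapsto k^{1/(2q)}\pi(x)k^{1/(2q)}
\]
are isometries $L^q(\M)\to L^q(\N)$ for all $q$. They are restrictions of one embedding of the cores, and so respect products.

\begin{definition}
Let $\pi$ and $k$ be as above. Let $\alpha,\beta\in L^2(\N)$ and $a,b\geq0$ satisfy
\begin{equation}\label{dom}
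\tr(\alpha\pi(x)\alpha^*)\leq a^2\varphi(x),\qquad\tr(\beta^*\pi(x)\beta)\leq b^2\varphi(x)\qquad(x\in\M_+).
\end{equation}
The \emph{weighted composition operator} with symbol $\pi$ and weights $\alpha,\beta$ is the continuous extension to $L^p(\M)$ of
\[
S(h^{1/(2p)}xh^{1/(2p)})=\alpha\,k^{1/(2r)}\pi(x)k^{1/(2r)}\,\beta\qquad(x\in\M).
\]
\end{definition}

\begin{proposition}\label{bounded}
This extension exists, and $\|S\|_{\cb}\leq ab$. Moreover there are linear maps $A,B:L^{2p}(\M)\to L^{2p}(\N)$ such that, for $\xi,\eta\in L^{2p}(\M)$ and $x\in\M$,
\[
S(\xi\eta)=A(\xi)B(\eta),\qquad A(\xi x)=A(\xi)\pi(x),\qquad B(x\eta)=\pi(x)B(\eta).
\]
\end{proposition}

\begin{proof}
By \eqref{dom}, $V(h^{1/2}x)=\alpha\pi(x)$ and $W(xh^{1/2})=\pi(x)\beta$ define a right and a left module map on $L^2(\M)$, of norms at most $a$ and $b$.

A bilinear map $\Phi$ on $L^q(\M)\times L^{q'}(\M)$ with $\Phi(\xi x,\eta)=\Phi(\xi,x\eta)$ is a linear function of the product $\xi\eta$ (compare \cite{JS}). Indeed, suppose that $\sum\xi_i\eta_i=0$. Write $\xi_i=\xi c_i$ with $\xi=(\sum\xi_i\xi_i^*)^{1/2}$ and $c_i\in\supp(\xi)\M$. Then $\sum c_i\eta_i=0$, and so $\sum\Phi(\xi_i,\eta_i)=0$.

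We may thus define $A(\xi z)=V(\xi)C_\pi(z)$ and $B(z\eta)=C_\pi(z)W(\eta)$ for $\xi,\eta\in L^2(\M)$ and $z\in L^{2r}(\M)$. We may then define $S$ on all of $L^p(\M)$ by the formula in the statement. This gives $S(\xi z\eta)=V(\xi)C_\pi(z)W(\eta)$ for $z\in L^r(\M)$, which contains the required formula. The norm estimate follows from \eqref{fact}.
\end{proof}

\section{Identifying the operators on $L^p$}

\subsection*{Preamble}

The passage from a bounded operator $T:L^p(\M)\to L^p(\N)$ to its symbol has four steps:
\begin{enumerate}
\item[(I)] decomposing a matrix $[T(\xi_i\eta_j)]$ into a part of bounded size, the transpose of such a part, and an error;
\item[(II)] splitting $T$ into a completely bounded and a completely co-bounded operator;
\item[(III)] finding, for a completely bounded operator, a density $k$ by maximising a concave function;
\item[(IV)] showing that extremality of $k$ forces a $*$-homomorphism which intertwines the modular groups.
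\end{enumerate}
Only Step (II) uses the McDuff property. The first two steps take place among the measurable operators of the core.

\subsection*{Step (I): A second order estimate}

For a finite matrix $X$ of $\tau$-measurable operators put
\[
\omega_t(X)=\tau\big(\min(|X|/t,1)\big)=\min_{X=X'+X''}\big(\rk X'+\|X''\|_{1,\tau}/t\big),
\]
\[
\wn{X}=\sup_{t>0}t^p\omega_t(X),\qquad
\nu(X)=\inf_g\Big(\tau(g)+\sum_{i,j}\|g^\perp X_{ij}g^\perp\|_{2,\tau}^2\Big).
\]
The infimum is over the projections $g\in\widetilde\N$. The functional $\wn{\cdot}$ is subadditive and lower semicontinuous in measure, and $\wn{X}=\|X\|_p^p/(1-p)$ for matrices over $L^p(\N)$. We have $\nu(X+Y)\leq2\nu(X)+2\nu(Y)$ and $\nu(X)\leq\sum\nu(X_{ij})$. For single operators, $\nu(x)\leq\omega_1(x)$, and $\nu(x_n)\to0$ implies $x_n\to0$ in measure.

Let $\gamma$ denote a standard complex Gaussian vector. By a \emph{base point} we mean the random vector $\sqrt s\,\gamma$, where $s$ is independent of $\gamma$ and uniform on $[0,1]$.

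\begin{lemma}\label{first}
Let $y_1,\dots,y_n\in L^p(\N)$, let $\zeta$ be a base point, and put $y=\sum\zeta_iy_i$. Then
\[
\EE\sum_i\big\|(1+yy^*)^{-1/2}y_i(1+y^*y)^{-1/2}\big\|_{2,\tau}^2\leq C\,\EE\Big\|\sum_i\gamma_iy_i\Big\|_p^p .
\]
\end{lemma}

\begin{proof}
First let the $y_i$ be bounded elements of finite rank in the core, and put $F(\zeta)=\tau(\log(1+y^*y))$. With $R=(1+y^*y)^{-1}$ we have $\partial_iF=\tau(Ry^*y_i)$, and hence
\[
\bar\partial_i\partial_iF=\tau\big(Ry_i^*(1-yRy^*)y_i\big)=\tau\big(Ry_i^*(1+yy^*)^{-1}y_i\big).
\]
The heat equation gives $\frac{d}{ds}\EE F(\sqrt s\gamma)=\EE\sum_i(\bar\partial_i\partial_iF)(\sqrt s\gamma)$. So the left side of the asserted inequality equals $\EE F(\gamma)$, which is at most $2\EE\Lambda(\sum\gamma_iy_i)$. The general case follows by truncation and Fatou's lemma, as in Lemma \ref{concave}.
\end{proof}

\begin{proposition}\label{second}
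Let $x=[x_{ij}]$ be a finite matrix over $L^p(\N)$. Suppose that $\EE\|\sum z_i\gamma_jx_{ij}\|_p^p\leq A$, for $z$ independent of $\gamma$, both when $z$ is standard Gaussian and when $z$ is uniform on the torus. Then $x=X+Y+Z$ with
\[
\wn{X}+\wn{Y^t}+\nu(Z)\leq CA .
\]
\end{proposition}

\begin{proof}
Let $\zeta,\zeta'$ be base points and $z$ uniform on the torus, all independent. Put
\[
a_i=\sum_j\zeta_j'x_{ij},\quad b_j=\sum_i\zeta_ix_{ij},\quad a(z)=\sum_iz_ia_i,\qu x_j(z)=\sum_iz_ix_{ij}.
\]
Let $y=\sum\zeta_ia_i=\sum\zeta_j'b_j$, and let
\[
\hat y_j=\begin{pmatrix}b_j&x_j(z)\\0&b_j\end{pmatrix},\qquad
\hat y=\sum_j\zeta_j'\hat y_j=\begin{pmatrix}y&a(z)\\0&y\end{pmatrix}.
\]
Write $W_j(z)=(1+\hat y\hat y^*)^{-1/2}\hat y_j(1+\hat y^*\hat y)^{-1/2}$. Apply Lemma \ref{first} to the two expansions of $y$ and to that of $\hat y$. We can then fix $\zeta,\zeta'$ so that $\|y\|_p^p$, the sums in that lemma for $(a_i)$ and for $(b_j)$, and $\EE_z\sum_j\|W_j(z)\|_{2,\tau}^2$ are all at most $CA$.

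Let $e_t=1_{(t,\infty)}(|y^*|)$ and $f_t=1_{(t,\infty)}(|y|)$. Then $\tau(e_t)=\tau(f_t)\leq CAt^{-p}$ and
\begin{equation}\label{levels}
\sum_i\|e_t^\perp a_if_t^\perp\|_{2,\tau}^2+\sum_j\|e_t^\perp b_jf_t^\perp\|_{2,\tau}^2\leq CAt^{2-p}.
\end{equation}
For $t=1$ this follows from our choice, and for other $t$ by applying the dual action. Write $e=e_1$ and $f=f_1$. Let $G=fGe$ be the contraction with $Gy=f$ and $yG=e$, and put
\[
X^0_{ij}=e^\perp a_iGb_jf^\perp,\qquad Y^0_{ij}=e^\perp b_jGa_if^\perp .
\]
For $m\geq0$ the part $(f_{2^m}-f_{2^{m+1}})G$ of $G$ has norm at most $2^{-m}$. By \eqref{levels} it contributes to $X^0$ a matrix of $\|\cdot\|_{1,\tau}$-norm at most $CA2^{m(1-p)}$. The part $f_{2^m}G$ contributes a matrix of rank at most $CA2^{-mp}$. Splitting at $2^m\approx t$ gives $\omega_t(X^0)\leq CAt^{-p}$ for $t\geq1$, and for $t<1$ this follows from $\rk X^0\leq CA$. So $\wn{X^0}\leq CA$, and likewise $\wn{(Y^0)^t}\leq CA$. The same dyadic decomposition gives
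\begin{equation}\label{aG}
\sum_i\|e^\perp a_iG\|_{2,\tau}^2+\sum_i\|Ga_if^\perp\|_{2,\tau}^2\leq CA\sum_m2^{-mp}\leq CA .
\end{equation}

It remains to treat $D_{ij}=e^\perp x_{ij}f^\perp-X^0_{ij}-Y^0_{ij}$. Consider the row $L=(e^\perp,-e^\perp a(z)G)$ and the column $R=(-Ga(z)f^\perp,f^\perp)^t$. Then
\[
\sum_iz_iD_{ij}=L\hat y_jR,\quad L\hat y=(e^\perp y,\,e^\perp a(z)f^\perp),\quad\hat yR=(e^\perp a(z)f^\perp,\,yf^\perp)^t .
\]
The operator $(1+\hat y\hat y^*)^{1/2}$ is the row $(1,\hat y)$ times an isometry. Similarly $(1+\hat y^*\hat y)^{1/2}$ is a co-isometry times the column $(1,\hat y)^t$. Therefore, with $z_0=1$,
\begin{equation}\label{chaos}
\sum_{i\geq1}z_iD_{ij}=\Big(\sum_{l\geq0}z_l\lambda_l\Big)W_j'(z)\Big(\sum_{m\geq0}z_m\rho_m\Big).
\end{equation}
Here $W_j'(z)$ is a $4\times4$ matrix with the same $\|\cdot\|_{2,\tau}$-norm as $W_j(z)$. The outer factors are the row $(L,L\hat y)$ and the column obtained by placing $R$ over $\hat yR$. We have $\|\lambda_0\|^2,\|\rho_0\|^2\leq2$. By \eqref{levels} and \eqref{aG}, also $\sum_{l\geq1}(\|\lambda_l\|_{2,\tau}^2+\|\rho_l\|_{2,\tau}^2)\leq CA$. Hence the projection
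\[
g=e\vee f\vee1_{(1,\infty)}\Big(\sum_{l\geq1}\lambda_l\lambda_l^*\Big)\vee1_{(1,\infty)}\Big(\sum_{m\geq1}\rho_m^*\rho_m\Big)
\]
has trace at most $CA$. Replace $\lambda_l,\rho_m,D_{ij}$ by $g^\perp\lambda_l,\rho_mg^\perp,g^\perp D_{ij}g^\perp$. Now $\sum_{l\geq0}\lambda_l\lambda_l^*\leq3$ and $\sum_{m\geq0}\rho_m^*\rho_m\leq3$.

Let $\widehat W_j$ be the Fourier transform of $W_j'$, let $\epsilon_l$ be the unit vectors of the dual lattice, and put $\epsilon_0=0$. The coefficient of $z_i$ in \eqref{chaos} is $\sum_{l,m}\lambda_l\widehat W_j(\epsilon_i-\epsilon_l-\epsilon_m)\rho_m$. Thus $D_{ij}=\lambda_i\beta_j+\alpha_j\rho_i+Z^0_{ij}$, where
\[
\beta_j=\sum_m\widehat W_j(-\epsilon_m)\rho_m,\qquad\alpha_j=\sum_l\lambda_l\widehat W_j(-\epsilon_l),
\]
\[
Z^0_{ij}=\sum_{l,m\neq i}\lambda_l\widehat W_j(\epsilon_i-\epsilon_l-\epsilon_m)\rho_m-\lambda_i\widehat W_j(-\epsilon_i)\rho_i .
\]
For $l,m\neq i$, the frequency $\epsilon_i-\epsilon_l-\epsilon_m$ determines $i$ and $\{l,m\}$. So Parseval's identity bounds each of $\sum\|Z^0_{ij}\|_{2,\tau}^2$, $\sum\|\alpha_j\|_{2,\tau}^2$ and $\sum\|\beta_j\|_{2,\tau}^2$ by $CA$.

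The matrices $[\lambda_i\beta_j]$ and $[\alpha_j\rho_i]^t$ are each a column times a row, and so have $\|\cdot\|_{1,\tau}$-norm at most $CA$. Split each of them at the singular value $1$. The upper part has $\omega_t\leq CA\min(1,1/t)$, and we add it to $X^0$ or to $(Y^0)^t$ respectively. This defines $X$ and $Y$. The lower parts have squared $\|\cdot\|_{2,\tau}$-norm at most $CA$. The projection $g$ therefore shows that $\nu(x-X-Y)\leq CA$.
\end{proof}

\subsection*{Step (II): Separating the two orders of multiplication}

For an $n\times n$ block matrix $X$, let $\delta(X)$ be its diagonal part and $\Sigma(X)=\sum_iX_{ii}$. The second formula for $\omega_t$ gives $\omega_t(\delta(X))\leq n\,\omega_{nt}(X)$. Hence
\begin{equation}\label{diag}
\wn{\Sigma(X)}\leq\wn{\delta(X)}\leq n^{1-p}\wn{X}.
\end{equation}
For $0<t\leq1$ we also have
\begin{equation}\label{small}
\nu(\Sigma(Z))\leq t^{1-p}\wn{\delta(Z)}+\nu(Z)/t .
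\end{equation}
To see this, apply $\min(\lambda,1)\leq\min(\lambda,t)+\lambda^2/t$ to each $|g^\perp Z_{ii}g^\perp|$, and use $\nu(\Sigma(Z))\leq\tau(g)+\sum_i\omega_1(g^\perp Z_{ii}g^\perp)$. So $\Sigma(Z)$ is small in measure when $\nu(Z)$ is small and $\wn{\delta(Z)}$ is bounded.

The next lemma says that the decomposition of Step (I) is nearly unique.

\begin{lemma}\label{unique}
Let $X,Y$ be $n\times n$ matrices and $\kappa=\wn{X}+\wn{Y^t}$. Then
\[
\nu(X)\leq C\big(\kappa\log(2n)+\nu(X-Y)\big).
\]
\end{lemma}

\begin{proof}
Put $\kappa'=\kappa+\nu(X-Y)$. Discard the parts of $X$ and $Y^t$ with singular values at most $1$. These have squared $\|\cdot\|_{2,\tau}$-norm at most $\kappa$, and now $\rk X,\rk Y^t\leq\kappa$. By \emph{cutting} with $g$ we mean multiplying all entries by $g^\perp$ on both sides. This increases neither of these ranks, nor any norm. Cut with a projection nearly realising $\nu(X-Y)$, joined with all $1_{(t,\infty)}(|X_{ij}|)$ for $t=n^{2/p}$. At the cost of a projection of trace at most $C\kappa'$ we obtain
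\[
\|X\|_{2,\tau}^2\leq n^{4/p}\kappa,\qquad\|X-Y\|_{2,\tau}^2\leq C\kappa' .
\]

We claim that if $\|X-Y\|_{2,\tau}\leq\|X\|_{2,\tau}/8$, then a cut of trace at most $65\kappa$ halves $\|X\|_{2,\tau}^2$. After at most $C\log(2n)$ such cuts we have $\|X\|_{2,\tau}^2\leq C\kappa'$, so the claim proves the lemma.

Let $P$ and $P'$ be the left supports of $X$ and $Y^t$. Regard $X$ and $Y$ as columns indexed by the pairs $(i,j)$. In $M_n\otimes M_n\otimes\widetilde\N$, let $P$ act through $i$ and $P'$ through $j$. Then $PX=X$ and $P'Y=Y$. The operators $d=\Sigma(P)$ and $d'=\Sigma(P')$ have trace at most $\kappa$. With $g_1=1_{(1,\infty)}(d)$ and $U=P'g_1^\perp P$ we get $\tau(g_1)\leq\kappa$ and
\[
\|U\|_{2,\tau}^2=\tau(d'g_1^\perp dg_1^\perp)\leq\kappa .
\]
So $U=U_1+U_2$ with $\rk U_1\leq64\kappa$ and $\|U_2\|\leq1/8$. The right support $g_2\in\widetilde\N$ of the column $U_1X$ has trace at most $64\kappa$. Finally
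\[
\|g_1^\perp Xg_2^\perp\|_{2,\tau}^2=\langle U_2Xg_2^\perp,Y\rangle+\langle g_1^\perp Xg_2^\perp,X-Y\rangle\leq\Big(\frac9{64}+\frac18\Big)\|X\|_{2,\tau}^2 .
\]
Cutting with $g_1\vee g_2$ proves the claim.
\end{proof}

\begin{proposition}\label{split}
If $\M$ is McDuff, then each bounded $T:L^p(\M)\to L^p(\N)$ is uniquely a sum $T_1+T_2$ with $T_1$ completely bounded and $T_2$ completely co-bounded. The two bounds are at most $C\|T\|$.
\end{proposition}

\begin{proof}
Let $\|T\|\leq1$. Write $\M=\M_0\bar\otimes\bigotimes_{\mathbb N}M_2$, with $\M_0$ of type III and the trace on each $M_2$. For finite $I\subset\mathbb N$, let $(e_{ij})$ be the product matrix units of $\bigotimes_IM_2$, and let $n=2^{|I|}$. Put $\M_m=\M_0\otimes\bigotimes_{\{1,\dots,m\}}M_2$. The spaces $L^p(\M_m)$ have dense union in $L^p(\M)$. If $x\in L^p(\M_m)$ and $I\subset(m,\infty)$, then $x$ commutes with the $e_{ij}$ and $\|xe_{ij}\|_p^p=\|x\|_p^p/n$. Only such $I$ are considered below.

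A \emph{splitting of $x$ along $I$ of size $\Gamma$} is a decomposition
\[
[T(xe_{ij})]=X+Y+Z,\qquad\wn{X}+\wn{Y^t}+\nu(Z)\leq\Gamma n^{p-1}.
\]
By \eqref{diag}, each of $\wn{\delta(X)}$, $\wn{\delta(Y)}$ and $\wn{\delta(Z)}$ is then at most $\Gamma+C\|x\|_p^p$.

\emph{Existence.} Let $\mathbf x=[x_{ab}]$ be a matrix over $L^p(\M_m)$. By \eqref{fact}, $x_{ab}=\xi_a\eta_b$ with $\xi_a,\eta_b\in L^{2p}(\M_m)$ and $\|\sum\xi_a^*\xi_a\|_p=\|\sum\eta_b\eta_b^*\|_p=\|\mathbf x\|_p$. For orthonormal random variables $z_{ai}$, concavity gives
\[
\EE\Big\|\sum z_{ai}\xi_ae_{i1}\Big\|_{2p}^{2p}\leq\Big\|n\sum\xi_a^*\xi_ae_{11}\Big\|_p^p=n^{p-1}\|\mathbf x\|_p^p,
\]
and the same holds for the elements $e_{1j}\eta_b$. So Proposition \ref{second} applies, with $A=n^{p-1}\|\mathbf x\|_p^p$, to the matrix with entries $T(x_{ab}e_{ij})$, rows $(a,i)$ and columns $(b,j)$. The $(a,b)$ blocks of the resulting decomposition form a splitting of $x_{ab}$ of size $C\|\mathbf x\|_p^p$. By \eqref{diag},
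\begin{equation}\label{blocks}
\wn{\,[\Sigma(X^{ab})]\,}+\wn{\,[\Sigma(Y^{ab})]^t\,}\leq C\|\mathbf x\|_p^p .
\end{equation}

\emph{Restriction.} Take a splitting of $x$ of size $\Gamma$ along $I'\supset I$, and sum over the diagonal in the indices belonging to $I'\setminus I$. This gives a decomposition of $[T(xe_{ij})]$ along $I$ with the same $\Sigma(X)$. By \eqref{diag} it satisfies $\wn{X}+\wn{Y^t}\leq\Gamma n^{p-1}$. By \eqref{small}, each entry of its error has $\nu\to0$ as $|I'|\to\infty$. So it is a splitting of size $\Gamma+1$ once $I'$ is large enough.

\emph{Convergence.} Let $(X,Y,Z)$ and $(X',Y',Z')$ be splittings of $x$ along the same $I$, of size $\Gamma$. Lemma \ref{unique}, applied to $X-X'$ and $Y'-Y$, gives $\nu(X-X')\leq C\Gamma n^{p-1}\log(2n)$. By \eqref{small}, $\Sigma(X)-\Sigma(X')\to0$ in measure as $n\to\infty$, uniformly over all such pairs. Splittings along two different sets can both be compared with restrictions of one splitting along a much larger set. Thus $\Sigma(X)$ converges in measure as $|I|\to\infty$, uniformly over splittings of bounded size. Call the limit $T_1(x)$. It does not depend on $m$. Since $\Sigma(Z)\to0$ by \eqref{small}, we also have $\Sigma(Y)\to T_2(x):=T(x)-T_1(x)$.

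Linear combinations of splittings are splittings, so $T_1$ is linear. Applying $e^{s/p}\theta_s$ to a splitting of $x$ gives another one of comparable size. Hence $e^{s/p}\theta_s(T_1(x))=T_1(x)$, that is, $T_1(x)\in L^p(\N)$. Now \eqref{blocks} and lower semicontinuity give the required bounds on the dense subspace, and so everywhere.

For uniqueness, suppose that $T$ is both completely bounded and completely co-bounded. Since $\|[xe_{ij}]\|_p^p=n^{p-1}\|x\|_p^p$, we obtain splittings of bounded size by putting all of $[T(xe_{ij})]$ into $X$, and also by putting all of it into $Y$. So $T(x)=T_1(x)=0$.
\end{proof}

\subsection*{Step (III): Changing the density}

Let $Q:\mathcal H\times\mathcal K\to L^p(\N)$ be a bilinear map on separable Hilbert spaces. A \emph{test} is a pair of finite families $\bx=(\xi_i)$ in $\mathcal H$ and $\by=(\eta_j)$ in $\mathcal K$. We write $\|\bx\|^2=\sum\|\xi_i\|^2$ and $Q(\bx,\by)=[Q(\xi_i,\eta_j)]$. In this step we assume that
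\begin{equation}\label{norm}
\sup\{\|Q(\bx,\by)\|_p:\|\bx\|,\|\by\|\leq1\}=1 .
\end{equation}
If $\alpha$ is a row-valued map, $\alpha(\bx)$ denotes the matrix with rows $\alpha(\xi_i)$. Similarly $\beta(\by)$ has columns $\beta(\eta_j)$.

\begin{lemma}\label{finite}
Let $\varepsilon>0$, and let $V\subset\mathcal H$, $W\subset\mathcal K$ be finite dimensional subspaces on which the supremum in \eqref{norm} exceeds $(1-\varepsilon)^{1/p}$. Then there are a test in $V,W$ with $\|\bx\|^2,\|\by\|^2\leq1+\varepsilon$, and linear maps $\alpha$ on $V$ and $\beta$ on $W$ into the rows and the columns over $L^2(\N)$, with the following properties. If $Q(\bx,\by)=Ud$ is the polar decomposition, then
\begin{enumerate}
\item $Q(\xi,\eta)=\alpha(\xi)d^{1-p}\beta(\eta)$ on $V\times W$;
\item $\alpha(\bx)=Ud^{p/2}$ and $\beta(\by)=d^{p/2}$;
\item $|\tr(d^p)-1|\leq\varepsilon$ and $\|\alpha\|^2,\|\beta\|^2\leq1+\varepsilon$.
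\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_0$ be the matrix of $Q$ in orthonormal bases of $V$ and $W$. Fix $\delta>0$ with $\delta\dim V,\delta\dim W\leq\varepsilon$. Choose scalar density matrices $\rho,\rho'$ maximising $F=\|H\|_p^p$, where
\[
H=P^{1/2}H_0P'^{1/2},\qquad P=\rho+\delta,\qquad P'=\rho'+\delta .
\]
Then $H=Q(\bx,\by)$ for a test of the required size, and $|F-1|\leq\varepsilon$. Write $H=Ud$. Let $\alpha$ send the basis of $V$ to the rows of $P^{-1/2}Ud^{p/2}$, and let $\beta$ send the basis of $W$ to the columns of $d^{p/2}P'^{-1/2}$. Only the bounds for $\alpha$ and $\beta$ need proof.

Let $\rho_1$ be a density matrix and $c=P^{-1/2}(\rho_1-\rho)P^{-1/2}$. For $0<s<1$ put $H_s=(1+sc)^{1/2}H$. Then $F_s=\|H_s\|_p^p$ is the value belonging to $\rho+s(\rho_1-\rho)$, so $F_s\leq F$. H\"older's inequality, applied to $(1+sc)^{-1/2}|H_s^*|^{p/2}\cdot|H_s^*|^{1-p/2}$, gives
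\[
F\leq\big(\tr((1+sc)^{-1}|H_s^*|^p)\big)^{p/2}F_s^{1-p/2}.
\]
Hence $\tr((1+sc)^{-1}|H_s^*|^p)\geq\tr(|H_s^*|^p)$. Subtracting, dividing by $s$ and letting $s\to0$ gives $\tr(c|H^*|^p)\leq0$. Since $\rho\leq P$, it follows that
\[
\tr(P^{-1/2}\rho_1P^{-1/2}|H^*|^p)\leq F .
\]
For $\rho_1$ of rank one this says that $\|\alpha(\xi)\|_2^2\leq F\|\xi\|^2$. The argument for $\beta$ is symmetric.
\end{proof}

\begin{proposition}\label{density}
There are $k\in L^1(\N)_+$ with $\tr(k)=1$, and linear contractions $\alpha:\mathcal H\to L^2(\N)\supp(k)$ and $\beta:\mathcal K\to\supp(k)L^2(\N)$, such that
\[
Q(\xi,\eta)=\alpha(\xi)k^{1/r}\beta(\eta).
\]
Moreover there are tests $(\bx^n,\by^n)$ for which $\|\bx^n\|$, $\|\by^n\|$ and $\|Q(\bx^n,\by^n)\|_p$ tend to $1$, and contractive rows $w_n$ and columns $w_n'$ over $\N$, such that $w_n\alpha(\bx^n)$ and $\beta(\by^n)w_n'$ tend weakly to $k^{1/2}$.
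\end{proposition}

\begin{proof}
We work over $\N\bar\otimes B(\ell^2)$, regarding finite matrices as corners. Apply Lemma \ref{finite} with $\varepsilon_n\downarrow0$ and increasing subspaces $V_n,W_n$ with dense unions. Put $A_n=\alpha_nd_n^{(1-p)/2}$ and $B_n=d_n^{(1-p)/2}\beta_n$. We say that a quantity is \emph{small} if it is bounded by a function of $\varepsilon_n$ and $p$ alone which tends to $0$ with $\varepsilon_n$.

For $m>n$ let $K=A_m(\bx^n)^*A_m(\bx^n)$ and $L=B_m(\by^n)B_m(\by^n)^*$. H\"older's inequality gives $\|A_m(\bx)^*A_m(\bx)\|_p\leq(1+C\varepsilon_m)\|\bx\|^2$ for every family $\bx$ in $V_m$. Apply this to $\bx^n$, and to the concatenation of $\bx^n$ and $\bx^m$ divided by $\sqrt2$. Arguing likewise for $B_m$, we see that $K$, $L$, $(K+d_m)/2$ and $(L+d_m)/2$ all have norm at most $1+C\varepsilon_n$. On the other hand
\[
1-\varepsilon_n\leq\|A_m(\bx^n)B_m(\by^n)\|_p^p\leq\|K\|_p^{p/2}\|L\|_p^{p/2}.
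\]
By Lemma \ref{concave},
\begin{equation}\label{close}
\|K-d_m\|_p\ \text{ and }\ \|L-d_m\|_p\ \text{ are small.}
\end{equation}

For a unitary $u$ we may replace $(\alpha_m,d_m,\beta_m)$ by $(\alpha_mu^*,ud_mu^*,u\beta_m)$. This affects neither the factorisation of $Q$ nor \eqref{close}. Take $m=n+1$. A partial isometry in a finite corner extends to a unitary, so $u$ can be chosen to make $B_m(\by^n)$ positive, and then $B_m(\by^n)=L^{1/2}$. With $H=Q(\bx^n,\by^n)$, compute $H^*H$, $Q(\xi,\by^n)$ and $H^*Q(\bx^n,\eta)$ in both factorisations. For $\xi\in V_n$ and $\eta\in W_n$ this gives
\[
d_n^2=L^{1/2}KL^{1/2},\quad A_n(\xi)d_n^{1/2}=A_m(\xi)L^{1/2},\quad d_n^{3/2}B_n(\eta)=L^{1/2}KB_m(\eta).
\]
By \eqref{close}, the changes in $d_n$, $A_n(\xi)d_n^{1/2}$ and $d_n^{3/2}B_n(\eta)$ from $n$ to $n+1$ are small, for unit vectors $\xi$ and $\eta$. Choose the $\varepsilon_n$ so that these changes are at most $2^{-n}$, and compose the successive unitaries. Then all three sequences converge. Let $d=\lim d_n$ and $k=d^p$, so that $\tr(k)=1$.

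Fix $\xi\in\bigcup V_n$. The sequence $\alpha_n(\xi)$ is bounded, so $\alpha_n(\xi)d^{1-p/2}$ converges. In the core, $d^{(1-p)/2}$ differs from $d^{1-p/2}\cdot d^{-1/2}1_{(t,\infty)}(d)$ by an operator of norm at most $t^{(1-p)/2}$. Hence $\alpha_n(\xi)d^{(1-p)/2}$ is Cauchy in measure, and so converges in norm. By Lemma \ref{weak} its limit is $\alpha(\xi)k^{1/(2r)}$, where $\alpha(\xi)$ is any weak cluster point of $\alpha_n(\xi)\supp(k)$. The cluster point is therefore unique, and $\alpha$ extends to a linear contraction on $\mathcal H$. Construct $\beta$ in the same way. Then $A_n(\xi)\to\alpha(\xi)k^{1/(2r)}$ and $B_n(\eta)\to k^{1/(2r)}\beta(\eta)$, which yields the factorisation.

Letting $m\to\infty$ in \eqref{close} shows that $|\alpha(\bx^n)k^{1/(2r)}|\to k^{1/(2p)}$. So polar decomposition provides contractions $w_n$ with $w_n\alpha(\bx^n)k^{1/(2r)}\to k^{1/2}k^{1/(2r)}$. By Lemma \ref{weak}, $w_n\alpha(\bx^n)\to k^{1/2}$ weakly. The $w_n'$ are found likewise. Finally, as $\N$ is properly infinite, there is an infinite row $w$ over $\N$ with $w^*w=1$. Replacing $\alpha,k,\beta,w_n,w_n'$ by $\alpha w^*,wkw^*,w\beta,ww_n,w_n'w^*$ brings everything back to $\N$.
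\end{proof}

\subsection*{Step (IV): Finding the symbol}

\begin{proposition}\label{symbol}
Each completely bounded $S:L^p(\M)\to L^p(\N)$ is a weighted composition operator, with constants in \eqref{dom} satisfying $ab\leq\|S\|_{\cb}$.
\end{proposition}

\begin{proof}
Let $S\neq0$, and put $Q(\xi,\eta)=S(\xi h^{1/r}\eta)$ for $\xi,\eta\in L^2(\M)$. The supremum in \eqref{norm} is positive and at most $\|S\|_{\cb}$. We scale $S$ so that it equals $1$, and apply Proposition \ref{density}. We shall find an expected $\pi$ with density $k$ for which $\alpha$ and $\beta$ are module maps. Then $\alpha(h^{1/2})$ and $\beta(h^{1/2})$ are the required weights, with $a=b=1$.

\emph{Two states.} Let $\mathcal P=\supp(k)\N\supp(k)$. We may assume that $w_n=\supp(k)w_n$ and $w_n'=w_n'\supp(k)$. Taking limits along a free ultrafilter, weakly in $L^2(\mathcal P)$ in the first line, define for $x\in\M$
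\[
u(x)=\lim w_n\alpha(\bx^nx),\qquad v(x)=\lim\beta(x\by^n)w_n',
\]
\[
\varphi'(x)=\lim\sum_i\tr((\xi_i^n)^*\xi_i^nx),\qquad\varphi''(x)=\lim\sum_j\tr(\eta_j^n(\eta_j^n)^*x).
\]
Then $\varphi'$ and $\varphi''$ are states, $u(1)=v(1)=k^{1/2}$, and
\begin{equation}\label{uv}
\|u(x)\|_2^2\leq\varphi'(xx^*),\qquad\|v(x)\|_2^2\leq\varphi''(x^*x).
\end{equation}
The positive form $\varphi'(xy^*)-\tr(u(x)u(y)^*)$ vanishes at $(1,1)$, and hence at $(x,1)$. With the same argument for $v$ we get
\begin{equation}\label{states}
\tr(u(x)k^{1/2})=\varphi'(x),\qquad\tr(k^{1/2}v(x))=\varphi''(x).
\end{equation}
Both states are normal. Indeed, for a projection $e\in\M$, splitting $\bx^n$ as $\bx^n(1-e)+\bx^ne$ in $Q(\bx^n,\by^n)$ gives
\[
1\leq\varphi'(1-e)^{p/2}+\|S\|_{\cb}^p\|eh^{1/r}\|_r^p .
\]
So $\varphi'(e_j)\to0$ whenever $e_j\downarrow0$, and similarly for $\varphi''$.

\emph{A multiplicative relation.} Let $x,y$ be entire for $\sigma^\varphi$. Write $x^\flat=h^{-1/r}xh^{1/r}$ and $\mu=\frac12+\frac1r$. Since $Q(\xi x,\eta)=Q(\xi,x^\flat\eta)$,
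\begin{equation}\label{bal}
\alpha(\xi x)k^{1/r}\beta(\eta)=\alpha(\xi)k^{1/r}\beta(x^\flat\eta).
\end{equation}
For fixed $g,g'$, an equation $\zeta g=\zeta'g'$ defines a closed subspace of $L^2\oplus L^2$, and so passes to weak limits. Substituting the tests for $\xi$ and then for $\eta$, we obtain
\begin{equation}\label{bal2}
u(x)k^{1/r}\beta(\eta)=k^\mu\beta(x^\flat\eta),\qquad u(x)k^{1/r}v(y^\flat)=k^\mu v((xy)^\flat).
\end{equation}
Let $\Delta$ be the modular operator of $k$ on $L^2(\mathcal P)$. The case $y=1$ and Lemma \ref{modular} give $v(x^\flat)=\Delta^{-\mu}u(x)$.

Because $p<1$ we have $\mu>\frac12$, and so $m(y)=\Delta^{-1/2}u(y)$ is defined. By Lemma \ref{modular}, $m(y)k^{1/r}=k^{1/r}v(y^\flat)$. Thus \eqref{bal2} reads $u(x)m(y)k^{1/r}=u(xy)k^\mu$, that is,
\begin{equation}\label{mult}
u(x)m(y)=u(xy)k^{1/2}.
\end{equation}
In particular $\tr(u(y^*)m(y))=\varphi'(y^*y)$ by \eqref{states}. With \eqref{uv} and the Cauchy--Schwarz inequality, this gives
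\begin{equation}\label{lower}
\|m(y)\|_2^2\geq\varphi'(y^*y).
\end{equation}

\emph{The states equal $\varphi$.} As $\Delta$ fixes $k^{1/2}$, \eqref{states} gives $\varphi'(x)=\varphi''(x^\flat)$. For self-adjoint entire $x$, the function $z\mapsto\varphi''(\sigma^\varphi_z(x))$ is therefore real on both edges of the strip $0\leq\operatorname{Im}z\leq1/r$. It is bounded there, and hence constant. So $\varphi'=\varphi''$, and this state is invariant under $\sigma^\varphi$. By the Pedersen--Takesaki theorem its density is $ch$, with $c\geq0$ affiliated with the centraliser of $\varphi$.

Let $e_1,e_2$ be spectral projections of $c$ on which $c\leq t_1$ and $c\leq t_2$ respectively. Let $y\in e_1\M e_2$ be entire, and consider
\[
\Phi(z)=\Delta^{-z}u(h^zyh^{-z})\qquad(0\leq\operatorname{Re}z\leq\mu).
\]
Both $u(h^zyh^{-z})$ and its image $v((h^zyh^{-z})^\flat)$ under $\Delta^{-\mu}$ are entire in $z$ and bounded on the strip. So $\Phi$ is bounded and continuous there, and analytic inside. By \eqref{uv}, $\|\Phi\|_2^2$ is at most $t_1\varphi(yy^*)$ on the left edge and at most $t_2\varphi(yy^*)$ on the right edge. Put $y'=h^{1/2}yh^{-1/2}\in e_1\M e_2$. Then $\Phi(\frac12)=m(y')$ and $\varphi(y'^*y')=\varphi(yy^*)$. The three lines theorem and \eqref{lower} give
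\begin{equation}\label{lines}
\varphi'(y'^*y')\leq\|\Phi(\tfrac12)\|_2^2\leq t_1^{1-\vartheta}t_2^\vartheta\,\varphi(y'^*y'),\qquad\vartheta=\frac1{2\mu}<1 .
\end{equation}
Suppose that the spectrum of $c$ contains points $s_1<s_2$. Let $e_i$ correspond to $[s_i-\varepsilon,s_i+\varepsilon]$. Since $\M$ is a factor and the $e_i$ lie in the centraliser, $e_1\M e_2$ contains a non-zero entire element. Then \eqref{lines} gives $s_2-\varepsilon\leq(s_1+\varepsilon)^{1-\vartheta}(s_2+\varepsilon)^\vartheta$, which is false for small $\varepsilon$. So $c$ is a scalar, and $\varphi'=\varphi$.

\emph{The homomorphism.} Now take $e_1=e_2=1$ and $t_1=t_2=1$. Equality holds in \eqref{lines}, so $\|\Phi\|_2$ attains its maximum at an interior point. Hence $\Phi$ is constant, and on the left edge this says that
\begin{equation}\label{cov}
u(\sigma_t^\varphi(y))=\Delta^{it}u(y).
\end{equation}
Equality also holds in the Cauchy--Schwarz inequality which led to \eqref{lower}, so $m(y)=u(y^*)^*$. Thus \eqref{mult} becomes
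\begin{equation}\label{kernel}
u(x)u(y)^*=u(xy^*)k^{1/2}.
\end{equation}
By \eqref{uv}, both \eqref{cov} and \eqref{kernel} extend to all $x,y\in\M$.

By \eqref{kernel} the map $x\mapsto u(x)k^{1/2}$ is positive, so $u(x)u(x)^*\leq\|x\|^2k$. Hence $u(x)=k^{1/2}\pi(x)$ for a unique $\pi(x)\in\mathcal P$. Now \eqref{kernel} says that $\pi(x)\pi(y)^*=\pi(xy^*)$, so $\pi:\M\to\mathcal P$ is a unital $*$-homomorphism. By \eqref{states}, $\tr(k\pi(x))=\varphi(x)$, so $\pi$ is normal. By \eqref{cov}, $k^{it}\pi(x)k^{-it}=\pi(\sigma_t^\varphi(x))$. Takesaki's theorem \cite[IX.4.2]{Tak} shows that $\pi$ is expected, with density $k$.

Finally let $x$ be entire. The first equation in \eqref{bal2} now reads $k^\mu\pi(x^\flat)\beta(\eta)=k^\mu\beta(x^\flat\eta)$. Substituting the tests for $\eta$ alone in \eqref{bal} gives $\alpha(\xi x)k^\mu=\alpha(\xi)k^{1/r}v(x^\flat)=\alpha(\xi)\pi(x)k^\mu$. We may cancel $k^\mu$ in both equations. By density of the entire elements, $\alpha$ and $\beta$ are module maps.
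\end{proof}

\subsection*{The main result}

\begin{theorem}\label{main}
Let $0<p<1$. Let $\M$ be a type III factor and $\N$ a properly infinite von Neumann algebra, both with separable predual.
\begin{enumerate}
\item[(a)] An operator $S:L^p(\M)\to L^p(\N)$ is completely bounded if and only if it is a weighted composition operator. In that case $\|S\|_{\cb}$ is the minimum of $ab$ over all its representations.
\item[(b)] If $\M$ is McDuff, then each bounded $T:L^p(\M)\to L^p(\N)$ is uniquely of the form $T(x)=S_1(x)+S_2(x^\circ)$, where $S_1$ and $S_2$ are weighted composition operators on $L^p(\M)$ and $L^p(\M^{\op})$. We have $\|S_i\|_{\cb}\leq C\|T\|$, and $T$ is given by \eqref{form} for a normal Jordan $*$-morphism $J:\M\to\N$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is Propositions \ref{bounded} and \ref{symbol}. The decomposition in (b) follows from Proposition \ref{split} and from (a), applied to $\M$ and to $\M^{\op}$. For the last claim, let $(\pi_i,k_i,\alpha_i,\beta_i)$ be the data of $S_i$, with $\pi_2$ viewed as a $*$-antihomomorphism of $\M$. Take isometries $v_1,v_2\in\N$ with orthogonal ranges. Then \eqref{form} holds with $J=\sum v_i\pi_i(\cdot)v_i^*$, $k=\sum v_ik_iv_i^*$, $\alpha=\sum\alpha_iv_i^*$ and $\beta=\sum v_i\beta_i$.
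\end{proof}

\begin{corollary}
Let $\M$ be a McDuff factor of type III. If $\N$ is semifinite, then every bounded operator $L^p(\M)\to L^p(\N)$ is zero. If $\N$ is a type III factor, then a non-zero operator exists if and only if $\M$ or $\M^{\op}$ is isomorphic to a subfactor of $\N$ with a faithful normal conditional expectation. In that case $L^p(\M)$ embeds isometrically into $L^p(\N)$.
\end{corollary}

\begin{proof}
A non-zero operator yields a non-zero expected homomorphism of $\M$ or $\M^{\op}$. The range of a faithful normal conditional expectation on a semifinite algebra is semifinite, and a non-zero corner of a type III factor is isomorphic to the factor. The isometry $C_\pi$ gives the converse.
\end{proof}

\section{Identifying the isomorphism class of $L^p$}

A subfactor $\N\subset\M$ has \emph{finite index} if there are a normal conditional expectation $\cE:\M\to\N$ and $\lambda>0$ with $\cE(x)\geq\lambda x$ for all $x\geq0$. For type III factors this agrees with Kosaki's definition; see \cite{PP,Ko,BDH}.

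\begin{theorem}\label{iso}
Let $0<p<1$, and let $\M,\N$ be type III factors with separable preduals. Consider the following statements:
\begin{enumerate}
\item $L^p(\N)$ is isomorphic to $L^p(\M)$;
\item $L^p(\N)$ is isomorphic to a complemented subspace of $L^p(\M)$;
\item $\N$ is isomorphic to a subfactor of finite index in $\M$ or in $\M^{\op}$.
\end{enumerate}
Always $(3)\Rightarrow(1)\Rightarrow(2)$. If $\M$ and $\N$ are McDuff, the three statements are equivalent. Without this assumption, $L^p(\N)$ and $L^p(\M)$ are completely isomorphic if and only if $\N$ is isomorphic to a subfactor of finite index in $\M$.
\end{theorem}

\begin{proof}
\textbf{(3) $\Rightarrow$ (1):} We may assume that $\N\subset\M$ with expectation $\cE$ of finite index, and that $\varphi\circ\cE=\varphi$. We use the following properties of the basic construction $\M_1=\langle\M,e\rangle$ \cite{Ko,PP}. It is a type III factor, with a dual expectation $\cE_1$ onto $\M$ for which $\cE_1(e)$ is a scalar $\lambda>0$. The projection $e$ commutes with $\N$ and lies in the centraliser of $\varphi\circ\cE_1$. Also $exe=\cE(x)e$ for $x\in\M$, and $\M_1e=\M e$.

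Since $e$ is equivalent to $1$ in $\M_1$, there is $u\in\M$ with $ueu^*=1$ and $eu^*ue=e$. Then $x=u\cE(u^*x)$ for all $x\in\M$. Regard $L^p(\N)\subset L^p(\M)\subset L^p(\M_1)$. Each $y\in L^p(\N)$ commutes with $e$, and
\[
\lambda^{1/p}\|y\|_p=\|ye\|_p=\|eu^*(uy)e\|_p\leq\|u\|\,\|uy\|_p .
\]
So $y\mapsto uy$ is an isomorphism of $L^p(\N)$ onto a closed subspace of $L^p(\M)$. That subspace contains $u\N h^{1/p}=\M h^{1/p}$, and hence is everything. The same estimate holds for matrices, so the isomorphism is complete.

\textbf{(1) $\Rightarrow$ (2)} is trivial.

\textbf{(2) $\Rightarrow$ (3):} Let $TS$ be the identity of $L^p(\N)$, where $S$ maps into $L^p(\M)$. Decompose $T$ and $S$ by Proposition \ref{split}. Then $T_1S_1+T_2S_2$ is completely bounded and $T_1S_2+T_2S_1$ is completely co-bounded. By uniqueness, $T_1S_1+T_2S_2$ is the identity. The second term is a product of two completely bounded maps through $L^p(\M^{\op})$. For a complete isomorphism we may instead take $T_2=S_2=0$ from the start, and the McDuff property is not needed.

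Let $g\in L^{2p}(\N)$ be the $1/(2p)$-th power of the density of a faithful normal state. Let $\rho_i$ and $\pi_i$ be the symbols of $S_i$ and $T_i$ given by Theorem \ref{main}(a), and put $\Pi_i=\pi_i\circ\rho_i$. Since $S_i(gyg)$ has the form $\xi_i\rho_i(y)\eta_i$, Proposition \ref{bounded} provides $a_i,b_i\in L^{2p}(\N)$ with
\[
gyg=a_1\Pi_1(y)b_1+a_2\Pi_2(y)b_2\qquad(y\in\N).
\]
Let $P\in M_3(\N)$ be the join of the left supports of the columns $(\Pi_1(y)b_1,\Pi_2(y)b_2,yg)^t$, $y\in\N$. It commutes with every $\Pi_1(y)\oplus\Pi_2(y)\oplus y$, and $(a_1,a_2,-g)P=0$. If $P_{13}=P_{23}=0$, then $gP_{33}=0$. The third row of $P$ would then vanish, which is impossible as $g\neq0$. So some $P_{i3}$ with $i\leq2$ is non-zero. It satisfies $\Pi_i(y)P_{i3}=P_{i3}y$, and since $\N$ is a factor it is a multiple of an isometry $v$. Drop the index $i$, replacing $\M$ by $\M^{\op}$ if $i=2$. We now have
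\[
\pi(\rho(y))v=vy\qquad(y\in\N).
\]

Let $\cE$ be the faithful expectation onto $\pi(\M)$. Then $z=\pi^{-1}(\cE(vv^*))$ is a non-zero positive element of $\rho(1)\M\rho(1)$ commuting with $\rho(\N)$. Choose $\lambda>0$ with $q=1_{[\lambda,\infty)}(z)\neq0$. The map $\Psi(x)=v^*\pi(x)v$ is normal and positive, and $\Psi(\rho(y)x\rho(y'))=y\Psi(x)y'$. For $x\in q\M q$,
\[
\|\Psi(x^*x)\|=\|\pi(x)vv^*\pi(x)^*\|\geq\|xzx^*\|\geq\lambda\|x\|^2 .
\]
In particular $\Psi(q)$, which is central, is a scalar $t\in[\lambda,1]$. So $\mathcal F(x)=t^{-1}\rho(\Psi(x))q$ is a normal conditional expectation of $q\M q$ onto $\rho(\N)q$, and $\|\mathcal F(x)\|\geq\lambda\|x\|$ for $x\geq0$. Applying this to $(\varepsilon+\mathcal F(x))^{-1/2}x(\varepsilon+\mathcal F(x))^{-1/2}$ and letting $\varepsilon\to0$ gives $\mathcal F(x)\geq\lambda x$. Since $q\M q\cong\M$ and $\rho(\N)q\cong\N$, we are done.
\end{proof}

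The flow of weights of a factor is the restriction of $\theta$ to the centre of its core. A \emph{finite extension} of an ergodic flow will mean an ergodic flow with a finite-to-one non-singular factor map onto it. Injective type III factors with separable predual are classified by their flows of weights \cite{Co,Kr,Ha}. In particular each is McDuff and isomorphic to its opposite.

\begin{theorem}
Let $0<p<1$, and let $\M,\N$ be injective type III factors with separable preduals. Then $L^p(\M)$ and $L^p(\N)$ are isomorphic if and only if the flows of weights of $\M$ and $\N$ have a common finite extension.

In particular, for $0<\lambda,\mu<1$ the spaces $L^p(R_\lambda)$ and $L^p(R_\mu)$ are isomorphic if and only if $\log\lambda/\log\mu$ is rational. The three cases III$_0$, III$_\lambda$ with $0<\lambda<1$, and III$_1$ never give isomorphic spaces.
\end{theorem}

\begin{proof}
If the spaces are isomorphic, then by Theorem \ref{iso} $\N$ is isomorphic to a subfactor of finite index in $\M$. By the theorem of Hamachi and Kosaki \cite{HK}, the two flows of weights are then finite-to-one factors of a single flow. An ergodic component of that flow is a common finite extension.

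Conversely, take an $n$-to-one ergodic extension of the flow of $\M$. It is the skew product by a cocycle with values in the symmetric group. This cocycle extends $\theta$ to a trace-scaling action on $\widetilde\M\otimes\mathbb C^n$, whose restriction to the centre is the given extension. The crossed product $\mathcal Q$ is an injective type III factor with that flow of weights, and it contains $\widetilde\M\rtimes_\theta\mathbb R\cong\M$. Averaging over $\mathbb C^n$ is an equivariant expectation $\cE$ for which $\cE-\frac1n\mathrm{id}$ is completely positive. It extends to the crossed products with the same property, so $\M$ has finite index in $\mathcal Q$.

If the extension is common to both flows, the same construction for $\N$ gives a factor isomorphic to $\mathcal Q$. By Theorem \ref{iso}, $L^p(\M)\simeq L^p(\mathcal Q)\simeq L^p(\N)$.

The flow of $R_\lambda$ with $0<\lambda<1$ is translation on a circle of length $|\log\lambda|$, and its finite extensions are the circles of length $n|\log\lambda|$. The flow of $R_1$ is trivial and has no other finite extension. The flow of a type III$_0$ factor is not transitive, and neither are its extensions. This gives the remaining claims.
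\end{proof}

\end{document}
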